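\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\cost}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Rates for the Fermat distance]{Sharp convergence rates in nonhomogeneous Euclidean first-passage percolation}
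\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how fast the sample Fermat distance of $n$ random points on a compact $d$-dimensional manifold approaches its macroscopic limit. For a positive density of H\"older regularity $s\in(0,2]$, with $s\le1$ if there is a boundary, the error is at most $n^{-\theta/d+o(1)}$ uniformly over all pairs of points. Here $\theta=2s(1-\chi)/(s(1+\chi)+2(1-\chi))$ and $\chi$ is the fluctuation exponent of homogeneous Euclidean first-passage percolation. We prove that $\theta$ is optimal for every $s$, and that $\chi<1/2$ in every dimension $d\ge2$. In particular, for smooth densities on closed manifolds the error is polynomially smaller than $n^{-1/(2d)}$.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the following question:

\begin{quotation}
A sample of size $n$ is drawn from a density $f$ on a $d$-dimensional manifold. How far is the sample Fermat distance from its macroscopic limit?
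\end{quotation}

The sample Fermat distance is the least cost of a path through the sample, when a step of length $r$ costs $r^\alpha$. Groisman, Jonckheere and Sapienza \cite[Theorem 2.3]{GJS} proved that, after scaling, it is a consistent estimator of a geodesic distance weighted by a negative power of $f$. For two fixed points and a fixed $\eps>0$, they show that the error exceeds $\eps$ with probability at most $\exp(-c_1n^{c_2})$. To find the true size of the error one has to face two difficulties.

\begin{itemize}
\item \textit{Inhomogeneity.} The natural approach is to regard $f$ as constant on small balls. On a ball of radius $r$ this produces a relative error of order $r$, however smooth $f$ is. Balancing it against the known fluctuation bound $(rn^{1/d})^{-1/2}$ leads only to $n^{-1/(3d)}$.
\item \textit{Fluctuations.} Even for constant $f$ in a convex domain, the estimates of Howard and Newman \cite{HN2} stop at $n^{-1/(2d)+o(1)}$, which is not expected to be the truth.
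\end{itemize}

We overcome both and obtain three results.

\begin{itemize}
\item {\em Rate of convergence.} The fixed $\eps$ can be replaced by $n^{-\theta/d+\eps}$, simultaneously for all pairs of points. The exponent $\theta$ is an explicit function of the regularity of $f$ and of the fluctuation exponent $\chi$ of the homogeneous model. If $f$ has two bounded derivatives and there is no boundary, then $\theta=1-\chi$: neither inhomogeneity nor curvature has any cost.
\item {\em Optimality.} For no H\"older class can $\theta$ be increased. In the case of two derivatives, it is the exact exponent for \emph{every} positive density.
\item {\em Subdiffusivity.} We have $\chi<1/2$ for all $d\ge2$ and $\alpha>1$.
\end{itemize}

We do not find the value of $\chi$, which is conjectured to be $1/3$ in the plane. Our results show that finding it is equivalent to finding the numerical exponent in the statistical problem.

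\subsection*{Related work}
The homogeneous model is due to Howard and Newman \cite{HN,HN2}. Consistency for nonconstant densities was proved in \cite{HDH,GJS}, made uniform over all pairs in \cite{FBMG}, and extended to path-dependent costs in \cite{GJW}. In these results $\eps$ is fixed. Little, McKenzie and Murphy \cite{LMM} obtained the rate $n^{-1/(2d)}\log n$ for the uniform density on a convex set, away from the boundary. Garc\'ia Trillos, Little, McKenzie and Murphy \cite{GLMM} proved quantitative bounds for general densities on manifolds, between nearby points. Rates for different estimators of the same limit are given in \cite{Tau}.

The inequality $\chi<1/2$ was recently established for \emph{Riemannian} first-passage percolation, by Basu, Sidoravicius and Sly \cite{BSS1,BSS2} in the plane and by Armstrong and Bou-Rabee \cite{ABR} in all dimensions. There the cost of a curve is the integral of a bounded field with finite range of dependence, so the Howard--Newman model is not covered. Section \ref{homogeneous} owes much to these works. Working at extremal scales and improving tails by cutting into slabs are ideas from \cite{BSS1}, where random and nonrandom fluctuations are also compared in the plane. The scheme of Proposition \ref{prop:variance}, which combines finitely-valued labels for blocks with the averaging of Benjamini, Kalai and Schramm \cite{BKS}, is that of \cite{ABR}. The passage to nonhomogeneous processes without loss in the exponent, and the matching lower bounds, are to our knowledge new.

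\section{Definitions and main results}

Throughout, $d\ge2$, $\alpha>1$ and $\beta=(\alpha-1)/d$. We write $\overline{xy}$ for the segment from $x$ to $y$ and $B(A,r)$ for the open $r$-neighborhood of a point or set $A$. Points of $\R^d$ are written $z=(z^1,z^\perp)\in\R\times\R^{d-1}$.

Let $Q\subset\R^D$ be a locally finite set of \emph{particles}, and let $q(x)$ be the particle closest to $x$, with a fixed rule for ties. A \emph{$Q$-path} from $x$ to $y$ is a sequence of vertices $\pi=(z_0,\dots,z_m)$ with $z_0=x$, $z_m=y$ and $z_1,\dots,z_{m-1}\in Q$. Its \emph{steps} are the vectors $z_{i+1}-z_i$ and its \emph{cost} is $\cost(\pi)=\sum_i|z_{i+1}-z_i|^\alpha$. Let $D'_Q(x,y)$ be the infimum of the costs of these paths.

\begin{defn}
The \emph{sample Fermat distance} is $D_Q(x,y)=D'_Q(q(x),q(y))$. We set $D_\emptyset=0$.
\end{defn}

Let $\M\subset\R^D$ be a compact connected smooth $d$-dimensional submanifold, possibly with boundary. The closure of a bounded smooth domain of $\R^d$ is an example.

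\begin{defn}
For a continuous $f\colon\M\to(0,\infty)$, the \emph{Fermat distance} is
\[
\D_f(x,y)=\inf_\gamma\int_\gamma f^{-\beta},
\]
where $\gamma$ ranges over the rectifiable curves in $\M$ from $x$ to $y$.
\end{defn}

A family of events indexed by $\ell$ holds \emph{with overwhelming probability} (w.o.p.) if for some $c>0$ its probability is at least $1-\exp(-\ell^c)$ for all large $\ell$. The notion is unchanged if $\ell$ is replaced by a power of $\ell$, and it survives union bounds over polynomially many events.

\subsection{The fluctuation exponent}
Let $\Pi$ be a Poisson point process (PPP) of unit intensity on $\R^d$, let $T=D_\Pi$, and let $\mu=\lim_\ell \E T(0,\ell e_1)/\ell\in(0,\infty)$ be the time constant of \cite{HN}. Put
\[
X(u,v)=T(u,v)-\mu|u-v|,\qquad X_\ell=X(0,\ell e_1).
\]
By subadditivity $\E X_\ell\ge0$. We define
\[
\chi=\chi(d,\alpha)=\limsup_{\ell\to\infty}\frac{\log(1+\E X_\ell)}{\log\ell}.
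\]

\begin{thm}\label{thm:chi}
We have $\chi<1/2$. Moreover, for every $\eps>0$, w.o.p.
\begin{equation}\label{eq:uniform}
\sup_{u,v\in B(0,\ell)}|X(u,v)|\le\ell^{\chi+\eps}.
\end{equation}
\end{thm}

\subsection{Rate of convergence}
For $0<s\le1$, let $\mathcal H^s$ be the class of positive $s$-H\"older functions on $\M$. For $1<s\le2$, let it be the class of positive functions with an $(s-1)$-H\"older gradient. The sample $Q_n$ is either a PPP on $\M$ of intensity $nf$ or, if $\int f=1$, a set of $n$ independent points with density $f$. All the statements hold in both cases. Set
\[
\Err_n=\sup_{x,y\in\M}\big|n^\beta D_{Q_n}(x,y)-\mu\D_f(x,y)\big|,
\qquad
\theta(s)=\frac{2s(1-\chi)}{s(1+\chi)+2(1-\chi)} .
\]
The following is our main result.

\begin{thm}\label{thm:main}
Let $f\in\mathcal H^s$ with $0<s\le2$. If $\partial\M\ne\emptyset$, assume $s\le1$. For every $\eps>0$ there are $c>0$ and $n_0$ such that
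\[
\P\big(\Err_n>n^{-\theta(s)/d+\eps}\big)\le\exp(-n^c)\qquad\text{for all }n\ge n_0 .
\]
\end{thm}

Since $\theta(s)$ is strictly decreasing in $\chi$, Theorem \ref{thm:chi} gives a bound in which $\chi$ does not appear.

\begin{cor}
In the setting of Theorem \ref{thm:main} there is $\eta=\eta(d,\alpha,s)>0$ such that, almost surely,
\[
\Err_n=O\big(n^{-\frac{2s}{(3s+2)d}-\eta}\big).
\]
This is $O(n^{-1/(2d)-\eta})$ for $s=2$ and $O(n^{-2/(5d)-\eta})$ for Lipschitz densities.
\end{cor}

\begin{rem}
A continuous $f$ lies between two smooth functions that are as close as we wish. By monotonicity of $D'_Q$ in $Q$, Theorem \ref{thm:main} therefore implies the estimate of \cite{GJS} on $\M$, uniformly in $x$ and $y$. Unlike \cite{GJS}, we do not need $\M$ to be isometric to a flat domain. On the other hand, we do not treat unbounded domains or boundaries that are only $C^1$.
\end{rem}

\subsection{Optimality}
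Since $\Err_n\le Cn^\beta$, Theorem \ref{thm:main} gives $\E\Err_n\le n^{-\theta(s)/d+o(1)}$. This cannot be improved.

\begin{thm}\label{thm:sharp}
In the setting of Theorem \ref{thm:main}, the equality
\[
\limsup_{n\to\infty}\frac{\log\E\Err_n}{\log n}=-\frac{\theta(s)}d
\]
holds in the following cases.
\begin{enumerate}
\item[(i)] If $s=2$, for every $\M$ and every $f\in\mathcal H^2$. Here $\theta(2)=1-\chi$.
\item[(ii)] If $0<s<2$ and $\M$ contains a flat $d$-dimensional ball, for some probability density $f\in\mathcal H^s$.
\end{enumerate}
\end{thm}

The restriction $s\le1$ in the presence of a boundary cannot be removed in general; see Remark \ref{rem:boundary}.

\subsection{Organization of the paper}
Section \ref{homogeneous} proves Theorem \ref{thm:chi}. In Section \ref{nonhomogeneous} we compare a slowly varying PPP with a homogeneous one along a macroscopic geodesic. Section \ref{manifolds} assembles these local estimates to prove Theorems \ref{thm:main} and \ref{thm:sharp}(i). In Section \ref{confinement} we bound from below the cost of keeping a path in a thin cylinder, and deduce Theorem \ref{thm:sharp}(ii). The positive constants $c,C$ may change from line to line.

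\section{Homogeneous PPP}\label{homogeneous}

We start with a deterministic fact that will be used in all sections.

\begin{lem}\label{lem:spacing}
Suppose that any $x,y\in S\subset\R^D$ are joined in $S$ by a curve of length at most $K|x-y|$, and that every point of $S$ is within $\rho$ of $Q\subset S$. Then, with $C=C(K,\alpha)$,
\[
D'_Q(x,y)\le C\rho^{\alpha-1}(|x-y|+\rho),\qquad |D_Q(x,y)-D_Q'(x,y)|\le C\rho^\alpha,
\]
and the steps of minimizing $Q$-paths have length at most $C\rho$. If $S=\R^d$ and only the points of $B(0,r+2\rho)$ are known to be within $\rho$ of $Q$, this remains true for $x,y\in B(0,r)$ and for steps with an endpoint in $B(0,r)$.
\end{lem}

\begin{proof}
For the first bound, mark points at spacing $\rho$ on the curve and move them to nearby particles. A step of length $\lambda$ of a minimizing path then satisfies $\lambda^\alpha\le C\rho^{\alpha-1}(\lambda+\rho)$, so $\lambda\le C\rho$. In the local version, insert instead a particle near the point of the step at distance $2\rho$ from its endpoint, to get $\lambda^\alpha\le(3\rho)^\alpha+(\lambda-\rho)^\alpha$. The second bound follows by modifying the two ends of a minimizing path.
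\end{proof}

We use two results of Howard and Newman. Almost surely, for all $u,v$ there is a unique self-avoiding minimizing path $r(u,v)$ from $q(u)$ to $q(v)$ \cite[Proposition 1.1]{HN2}. For every $\eps>0$, w.o.p.\ $|X_\ell|\le\ell^{1/2+\eps}$ \cite[Theorem 2.2]{HN2}.

As in \cite{NP,HN2}, geodesics are controlled by the following observation. If $z$ is a vertex of $r(u,v)$ at distance $h$ from $\overline{uv}$, then
\begin{equation}\label{eq:defect}
\begin{split}
X(u,v)-X(u,z)-X(z,v)&=\mu\big(|u-z|+|z-v|-|u-v|\big)\\
&\ge c\min\{h,h^2/|u-v|\}.
\end{split}
\end{equation}

\begin{lem}\label{lem:apriori}
Let $\Omega_\ell$ be the event that for all $u,v\in B(0,\ell^{1.1})$ we have $|X(u,v)|\le\ell^{0.6}$ and $r(u,v)\subset B(\overline{uv},\ell^{0.9})$, and that $u-q(u)$ and all the steps of $r(u,v)$ have length at most $\ell^{0.1}$. There is $c_0\in(0,1)$ such that $\P(\Omega_\ell^c)\le\exp(-\ell^{c_0})$ for large $\ell$.
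\end{lem}

\begin{proof}
W.o.p.\ every point of $B(0,\ell^2)$ is within $\ell^{1/(20\alpha)}$ of $\Pi$, and $|X|\le\ell^{0.6}/2$ for all pairs of integer points of $B(0,3\ell^{1.1})$ at distance at least $\ell^{1/2}$. Lemma \ref{lem:spacing} then bounds the steps, and gives $|X|\le\ell^{0.6}$ for all pairs in $B(0,2\ell^{1.1})$. A first vertex outside $B(\overline{uv},\ell^{0.9})$ would contradict \eqref{eq:defect}.
\end{proof}

On $\Omega_\ell$, erasing the particles outside $B(\overline{uv},\ell^{0.9})$ changes neither $T(u,v)$ nor $r(u,v)$. This will be our source of independence. We also have the crude bound
\begin{equation}\label{eq:crude}
\sup_{u,v\in B(0,\ell)}T(u,v)\le(4\ell+2|q(0)|)^\alpha,\qquad \P(|q(0)|>t)=e^{-ct^d},
\end{equation}
which allows us to neglect $\Omega_\ell^c$ in expectations.

\subsection{Extremal scales}
Let $\kappa=c_0/(4\alpha)$. Let $Z(\ell,r)$ be the supremum of $|X(u,v)|$ over $u,v\in B([0,\ell]e_1,r)$. For $\ell\in\{1,2,4,\dots\}$, let $\sigma^*(\ell)$ be the least $\sigma\in\{1,2,4,\dots\}$ such that
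\begin{equation}\label{eq:sigma}
\P\big(Z(\ell,\sqrt{\ell\sigma})>t\sigma\big)\le e^{-t^\kappa}\qquad\text{for all }t\ge1 .
\end{equation}
If $m\ge\ell$ is large and $m^{0.6}\le\sigma\le m$, then \eqref{eq:sigma} holds: use $\Omega_m$ for $t\le m^{2\alpha}$ and \eqref{eq:crude} for larger $t$. Hence $\sigma^*$ is finite and
\[
\chi^*:=\limsup_{\ell\to\infty}\frac{\log\sigma^*(\ell)}{\log\ell}\in[0,0.6].
\]
There are polynomially many segments, of dyadic length in $[2\ell,4\ell]$, such that each pair in $B(0,\ell)$ lies within distance $1$ of one of them. So \eqref{eq:uniform} holds with $\chi^*$ in place of $\chi$, and $\chi\le\chi^*$. It remains to prove that $\chi=\chi^*<1/2$, and for this \emph{we may assume that $\chi^*>0$}.

We select scales known in function theory as P\'olya peaks. For $0<\eps<\chi^*/2$, the function $\psi(\lambda)=\max\{\lambda^{\chi^*-\eps},\lambda^{\chi^*+\eps}\}$ is submultiplicative. Given $m$, let $L$ maximize $\sigma^*(L)/\psi(L/m)$. Then $\sigma^*(\ell)\le\sigma^*(L)\psi(\ell/L)$ for all dyadic $\ell$. Also $L\to\infty$ as $m\to\infty$, because $\sigma^*(\ell)/\ell^{\chi^*-\eps}$ is unbounded. Letting $\eps\to0$, we obtain a sequence $L\to\infty$ with $\eps=\eps_L\to0$. Along it we define, for all $\ell>0$,
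\[
\sigma_\ell=\sigma^*(L)\psi(\ell/L),\qquad w_\ell=\sqrt{\ell\sigma_\ell}.
\]
These quantities satisfy
\begin{equation}\label{eq:peak}
\sigma^*(\ell)\le\sigma_\ell,\qquad\sigma_{\tau\ell}\le\psi(\tau)\sigma_\ell,\qquad\sigma_L=\sigma^*(L)=L^{\chi^*+o(1)},
\end{equation}
where the lower bound on $\sigma_L$ comes from $\sigma_1\ge1$.

For the rest of this section, a \emph{scale} is a number $\ell=\lambda L$ with $\lambda>0$ fixed. All statements are meant for $L$ large enough in the sequence, depending on $\lambda$ and on the other parameters already fixed. The constants $c,C$ depend only on $d$ and $\alpha$. At scale $\ell$ we put
\[
\Cyl_a=\{z\colon|z^1|<a\ell,\ |z^\perp|<aw_\ell\},
\]
and we call a pair $(u,v)$ \emph{$t$-regular} if $|X(u,v)|\le t\sigma_\ell$ and $r(u,v)\subset B(\overline{uv},\sqrt t\,w_\ell)$.

\begin{lem}\label{lem:regular}
The following hold at every scale $\ell$.
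\begin{enumerate}
\item[(a)] Let $a,t\ge1$ and $1/\ell\le\tau\le6$. The probability that $|X(u,v)|>t\tau^{\chi^*/2}\sigma_\ell$ for some $u,v\in\Cyl_a$ with $|u-v|\le\tau\ell$ is at most $C(a/\tau)^Ce^{-ct^\kappa}$.
\item[(b)] Let $a,t\ge1$. The probability that some pair in $\Cyl_a$ at distance at most $5\ell$ is not $t$-regular is at most $Ca^C(e^{-ct^\kappa}+e^{-\ell^{c_0}})$.
\item[(c)] Given $a\ge1$ and $\eta>0$ there is $\delta=\delta(a,\eta)>0$ such that, with probability at least $1-\eta$, we have $|X(u',v')-X(u,v)|\le\eta\sigma_\ell$ whenever $u,v\in\Cyl_a$, $|u-v|\le4\ell$ and $u'-u,\,v'-v\in\Cyl_\delta$.
\end{enumerate}
In {\rm(a)} and {\rm(b)}, the required size of $L$ does not depend on $a,t,\tau$.
\end{lem}

\begin{proof}
(a) For dyadic $m\le4\tau\ell$, consider the pairs with $m/4<|u-v|\le m/2$, omitting the lower bound if $m=1$. Put $x=\sigma_\ell/\sigma^*(m)$, so that $x\ge c(\ell/m)^{\chi^*/2}$ by \eqref{eq:peak}. Round $u,v$ to points $u',v'$ of the grid $\delta(\ell\Z\times w_\ell\Z^{d-1})$, where $\delta=c(m/\ell)^{3/2}x^{-1/2}/a$ with $c$ small. Then $|u-u'|,|v-v'|\le m/100$. For $m>1$, the distance from $u$ to the line through $u',v'$ is
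\[
\frac{|(u-u')\wedge(v'-u')|}{|v'-u'|}\le\frac{C\delta a\ell w_\ell}m<\sqrt{m\sigma^*(m)},
\]
and likewise for $v$. Thus each of our pairs lies within $\sqrt{m\sigma^*(m)}$ of one of $C(ax)^C$ segments of length $m$; for $m=1$ this is clear. Now use \eqref{eq:sigma} and isotropy. With $x_m=\tau^{\chi^*/2}x\ge c(\tau\ell/m)^{\chi^*/2}$, the probability is at most
\[
C(a/\tau)^C\sum_mx_m^Ce^{-(tx_m)^\kappa}\le C(a/\tau)^Ce^{-ct^\kappa}\sum_mx_m^{-1}\le C(a/\tau)^Ce^{-ct^\kappa}.
\]

(b) We may work on the intersection of $Ca^d$ translates of $\Omega_\ell$. If $r(u,v)$ leaves $B(\overline{uv},\sqrt t\,w_\ell)$, then $\sqrt t\,w_\ell\le\ell^{0.9}$, and the first vertex $z$ outside belongs to $\Cyl_{a+2\sqrt t}$. By \eqref{eq:defect}, one of the three pairs formed by $u,v,z$ has $|X|\ge ct\sigma_\ell$. Apply (a).

(c) By (b) we can choose $t$ such that, with probability $1-\eta/2$, the event $\Omega_\ell$ holds and all pairs in $\Cyl_{a+1}$ at distance at most $5\ell$ are $t$-regular. Put $b=a+1+\sqrt t$. By (a) we can choose $\tau$ such that, with probability $1-\eta/2$, $|X|\le\eta\sigma_\ell/8$ for all pairs in $\Cyl_b$ at distance at most $4\tau\ell$. Let $\delta\le\tau/4$.

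We move one endpoint at a time, and by symmetry it suffices to prove $X(u',v)-X(u,v)\le\eta\sigma_\ell/2$. This is clear if $|u-v|\le3\tau\ell$. Otherwise let $z$ be the first vertex of $r(u,v)$ with $|z-u|\ge\tau\ell$, and put $\phi(p)=|p-z|-|p-v|$. Going from $u'$ to $v$ through $z$ gives
\[
X(u',v)-X(u,v)\le X(u',z)-X(u,z)+\mu\big(\phi(u')-\phi(u)\big).
\]
On $\overline{uu'}$, the gradient of $\phi$ is the difference of two unit vectors. Both make an angle at most $\vartheta=Cbw_\ell/(\tau\ell)$ with the same vector $\pm e_1$. Hence the first component of the gradient is $O(\vartheta^2)$ and the others are $O(\vartheta)$. It follows that $|\phi(u')-\phi(u)|\le C\delta b^2\tau^{-2}\sigma_\ell$, and we take $\delta$ small.
\end{proof}

By (a), all moments of the suprema above are bounded at scale $\sigma_\ell$, so (c) also holds in the $L^2$ sense. Next we show that $\sigma_L$ is the true order of the fluctuations.

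\begin{lem}\label{lem:nondegenerate}
$\P\big(Z(L,w_L)>\sigma_L/2\big)\ge c$.
\end{lem}

\begin{proof}
We will find $t_0$, independent of $L$, such that
\begin{equation}\label{eq:tail}
\P\big(Z(L,w_L)>t\sigma_L/2\big)\le e^{-t^\kappa}\qquad\text{for }t\ge t_0 .
\end{equation}
By minimality, \eqref{eq:sigma} fails for $\ell=L$ and $\sigma=\sigma_L/2$. It must then fail at some $t\in[1,t_0]$, which proves the lemma.

By \eqref{eq:crude} we may assume $t\le L^{2\alpha}$. Let $\ell=L/M$ for a large integer $M$. For $-1\le i\le M$, let $Z_i$ be the supremum of $|X|$ over pairs in
\[
\{i\ell\le z^1\le(i+2)\ell,\ |z^\perp|<2\min(tw_L,L^{0.9})\}.
\]
Suppose that $\Omega_L$ holds and that all pairs in $B([0,L]e_1,w_L)$ are $t^2$-regular at scale $L$. This fails with probability at most $Ce^{-ct^{2\kappa}}$. For such a pair, with $u^1\le v^1$, consider the hyperplanes $z^1=i\ell$ with $u^1<i\ell<v^1-\ell/2$. Cutting $\overline{uv}$ at them gives $X(u,v)\le\sum Z_i$. Cutting $r(u,v)$ at its first vertex beyond each of them gives $X(u,v)\ge-\sum Z_i$.

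Let $\tilde Z_i$ be the minimum of $L$ and the value of $Z_i$ computed from the particles with $(i-1)\ell\le z^1<(i+3)\ell$. Then $\tilde Z_i=Z_i$ on $\Omega_L$, and the $\tilde Z_i$ are independent within each residue class modulo $4$. By Lemma \ref{lem:regular}(a), $\E\exp(c(\tilde Z_i/\sigma_\ell)^\kappa)\le(CMt)^C$. Using H\"older's inequality, the subadditivity of $x^\kappa$ and $\sigma_L\ge M^{\chi^*/2}\sigma_\ell$, we get
\[
\P\Big(\sum_i\tilde Z_i>t\sigma_L/2\Big)\le(CMt)^{CM}\exp\big(-cM^{\kappa\chi^*/2}t^\kappa\big).
\]
Choosing first $M$ and then $t_0$ large gives \eqref{eq:tail}.
\end{proof}

\subsection{The variance}
The next lemma will show that a geodesic seldom visits atypical regions.

\begin{lem}\label{lem:entropy}
Let $J$ be a discrete random variable with entropy $H(J)$. For each of its values $j$, let $A_1(j),\dots,A_m(j)$ be independent events of probability at most $p$. Then $\sum_i\P(A_i(J))\le H(J)+2mp$.
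\end{lem}

\begin{proof}
Let $S_j=\sum_i\mathbf 1_{A_i(j)}$ and $p_j=\P(J=j)$. By Jensen's inequality,
\[
\E[S_J+\log p_J]\le\log\E\sum_jp_je^{S_j}\le(e-1)mp.\qedhere
\]
\end{proof}

We also need Talagrand's inequality for finite alphabets \cite{Tal,CEL}. Let $G$ be a function of i.i.d.\ variables $\zeta_j$, each of whose values has probability at least $p_*$. Let $\partial_jG$ be $G$ minus its average over $\zeta_j$. The inequality states that
\[
\Var G\le C(p_*)\sum_j\frac{\|\partial_jG\|_2^2}{1+\log(\|\partial_jG\|_2/\|\partial_jG\|_1)}.
\]
Consequently, for every $\Theta>1$,
\begin{equation}\label{eq:talagrand}
\Var G\le C(p_*)\sum_j\Big(\frac{\|\partial_jG\|_2^2}{\log\Theta}+\Theta\,\|\partial_jG\|_2\|\partial_jG\|_1\Big).
\end{equation}
By martingale convergence, \eqref{eq:talagrand} extends to square integrable functions of countably many variables.

\begin{ppn}\label{prop:variance}
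If $\chi^*\ge1/2$, then $\Var X_{\ell^*}=o(\sigma_{\ell^*}^2)$ for every scale $\ell^*$.
\end{ppn}

\begin{proof}
Let $M,N\ge2$ be integers and let $K\ge1$; they will be chosen later. We work at scale $\ell=\ell^*/(M-1)$ and write $\sigma=\sigma_\ell$, $w=w_\ell$. By \eqref{eq:peak} and the hypothesis, $M\sigma^2\le3\sigma_{\ell^*}^2$ and $w\ge\ell^{0.7}$.

Call $\{i\ell\le z^1<(i+1)\ell\}$ the $i$-th \emph{slab}, and cut it into \emph{blocks} with cross-sections $Kw(j+[0,1)^{d-1})$, $j\in\Z^{d-1}$. In Step 3 we attach to each block $\B$ a \emph{label} $\zeta_\B$. It is a function of $\Pi\cap\B$, and the same function for all blocks up to translation. Let $\Pi^{\B,1}$ be obtained from $\Pi$ by resampling $\B$ independently, and $\Pi^{\B,2}$ by resampling it conditionally on $\zeta_\B$. This is done independently for different blocks, and all these configurations have the law of $\Pi$. We use the same superscripts for quantities computed in them.

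Let $Y$ be independent of all this and uniform on $\{\ell/2\}\times[0,NKw)^{d-1}$. Put
\[
T_Y=T(Y,Y+\ell^*e_1),\qquad F=\E[T_Y\mid\Pi].
\]
Let $\Omega$ be the event that $\Omega_\ell$ holds for $\Pi$ and for all $\Pi^{\B,k}$ with $\B$ within $\ell^2$ of the origin. A block at distance $x\ge\ell^2$ affects $T_Y$ only if $\Omega_x$ fails before or after resampling. By \eqref{eq:crude}, these far blocks and the event $\Omega^c$ contribute $o(1)$ to the sums $\sum_\B\E(T_Y^{\B,k}-T_Y)_+^m$, $m=1,2$. For quantities indexed by $0\le i<M$ we write $\bar\E\xi_i=M^{-1}\sum_i\E[\xi_i\mathbf 1_\Omega]$, and similarly $\bar\P$.

\smallskip
\emph{Step 1: the effect of one block.} Assume $\Omega$. Let $u_0=Y$ and $u_M=v_{M-1}=Y+\ell^*e_1$. For $0<i<M$, let $u_i$ be the vertex of $r(u_0,u_M)$ that precedes the first one with $z^1\ge i\ell$. Let $v_{i-1}$ be the vertex that follows the last one with $z^1<i\ell$. Both are within $\ell^{0.1}$ of the hyperplane $z^1=i\ell$ and within $\ell^{0.9}$ of $\overline{u_0u_M}$. Hence \eqref{eq:defect}, applied to the vertex $u_i$ of $r(u_0,v_{i-1})$, gives $|u_i-v_{i-1}|\le C\ell^{0.6}\le w$.

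Put $\Delta_i=|u_{i+1}^\perp-u_i^\perp|/w$. Let $t_i$ be the least integer $t\ge1$ such that $(u_i,v_i)$ and $(u_i,u_{i+1})$ are $t$-regular in $\Pi$, and in every $\Pi^{\B,k}$ with $\B$ a block of slab $i$ meeting $B(\overline{u_iv_i},\sqrt t\,w)$. On $\Omega$ we have $t_i\le\ell$.

All the vertices of $r(u_0,u_M)$ in slab $i$ belong to $r(u_i,v_i)$. Therefore, for $\B$ in slab $i$,
\begin{equation}\label{eq:oneblock}
T_Y^{\B,k}-T_Y\le X^{\B,k}(u_i,v_i)-X(u_i,v_i).
\end{equation}
Moreover $T_Y^{\B,k}\le T_Y$ if $\B$ misses $B(\overline{u_iv_i},\sqrt{t_i}\,w)$, and also if $\B$ lies outside the slabs $0,\dots,M-1$. Counting the remaining blocks, we get for $m=1,2$
\begin{equation}\label{eq:V}
\sum_{\B\subset\text{slab }i}(T_Y^{\B,k}-T_Y)_+^m\le\sigma^mV_i,\qquad V_i:=C(1+\Delta_i)t_i^{d+2}.
\end{equation}

\emph{Step 2: bounds along the geodesic.} Let $\mathsf m=1+\bar\E\Delta_i<\infty$ and let $R\ge1$. Tile $\R^{d-1}$ by cubes of side $Rw$, using a grid with an independent uniform shift. Let $J_i$ be the cube containing $u_i^\perp$, with $J_i=J_0$ off $\Omega$. Suppose that to each $i$ and each cube $J$ of side $Rw$ we attach an event $A_i(J)$ of probability at most $p$, determined by the original and resampled contents of the slabs $i-2,\dots,i+2$. We claim that
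\begin{equation}\label{eq:typical}
\bar\P(A_i(J_i))\le C(\mathsf m/R)^{1/2}+2p .
\end{equation}
Indeed, the difference $\xi_i\in\Z^{d-1}$ between the indices of $J_{i+1}$ and $J_i$ satisfies $\E|\xi_i|\le C\E[\Delta_i\mathbf 1_\Omega]/R$, thanks to the shift. Any $\Z^{d-1}$-valued variable $\xi$ has entropy at most $C(\E|\xi|)^{1/2}$. So, given $Y$ and the shift, the entropy of the sequence $(J_i)$ is on average at most $CM(\mathsf m/R)^{1/2}$. Lemma \ref{lem:entropy}, applied to each residue class modulo $5$, proves the claim.

We will use \eqref{eq:typical} for events about pairs at distance at most $5\ell$ in the box
\[
J^{(i)}=[(i-1)\ell,(i+2)\ell]\times B(J,4Rw).
\]
They refer to $\Pi$ and to the configurations $\Pi^{\B,k}$ with $\B$ a block of slab $i$ meeting $J^{(i)}$. We call these $O(R^d)$ configurations \emph{relevant}. We always make such an event local by erasing the particles outside the five slabs. This changes its probability by at most $CR^Ce^{-\ell^{c_0}}$, and on $\Omega$ it does not affect the pairs in $B(0,\ell^{1.1})$.

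Let $A_i^t(J)$ be the event that one of these pairs is not $t$-regular in a relevant configuration. By Lemma \ref{lem:regular}(b), its probability is at most $CR^Ce^{-ct^\kappa}$ for $t\le\ell$. If $\sqrt t\le R$, $\Delta_i\le R$ and $A_i^t(J_i)$ fails, then $t_i\le t$. Taking $R=t^{2m}$ and using Markov's inequality for $\Delta_i$, we obtain $\bar\P(t_i>t)\le C_m\mathsf m^{1/2}t^{-m}$ for all integers $t,m\ge1$. Hence $\bar\E t_i^m\le C_m\mathsf m^{1/2}$ for all $m$.

On $\Omega$ we also have
\[
X(u_0,u_M)-\sum_iX(u_i,u_{i+1})=\mu\Big(\sum_i|u_{i+1}-u_i|-\ell^*\Big)\ge c\sigma\sum_i\Delta_i^2 .
\]
Since $\E|X(u_0,u_M)|\le C\sigma_{\ell^*}\le CM\sigma$, it follows that $\mathsf m^2\le2+2\bar\E\Delta_i^2\le C\mathsf m^{1/2}$. We conclude, using H\"older's inequality for the last bound, that
\begin{equation}\label{eq:moments}
\mathsf m\le C,\qquad\bar\E\Delta_i^2\le C,\qquad\bar\E t_i^m\le C_m,\qquad\bar\E V_i^{3/2}\le C .
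\end{equation}
These constants do not depend on $K,M,N$ or the choice of the labels.

\smallskip
\emph{Step 3: the labels.} Fix $\eta\in(0,1)$. By \eqref{eq:moments} we can choose $R=R(\eta)$ such that the first term in \eqref{eq:typical} and $\bar\P(\max\{\Delta_i,t_i\}>R)$ are at most $\eta$. Choose $t\ge R$ with $\P(A_i^t(J))\le\eta$, and set $K=(R+t)/\eta$. By Lemma \ref{lem:regular}(c), choose $\delta<1$ such that the following holds with probability $1-\eta$: in all relevant configurations, moving the points of a pair within $J^{(i)}$ by vectors of $\Cyl_\delta$ changes $X$ by at most $\eta\sigma$.

In each block $\B$ fix a net, of cardinality bounded in terms of $K$ and $\delta$, such that the sets $x+\Cyl_{\delta/2}$ with $x$ in the net cover $\B$. We take its points at distance at least $\delta\ell/4$ from the boundary of the slab. Let $X_\B$ be $X$ computed from $\Pi\cap\B$ and truncated to $[-t\sigma,t\sigma]$. The \emph{list} of $\B$ consists of the integers $\lfloor X_\B(x,x')/(\eta\sigma)\rfloor$ for all $x,x'$ in the net.

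Call a list \emph{rare} if its probability is less than $p_*$. The number of lists is bounded in terms of $\eta$. So we can choose $p_*=p_*(\eta)>0$ such that, with probability $1-\eta$, no block of slab $i$ meeting $J^{(i)}$ has a rare list before or after resampling. The label $\zeta_\B$ is the list of $\B$ if this is not rare, and the most likely list otherwise. Each value of the label has probability at least $p_*$.

By stationarity, $u_i^\perp$ is uniformly distributed modulo $Kw$. So, except with probability $C\eta$, it lies in the cross-section of a block $\B$ of slab $i$ at distance at least $3(R+t)w$ from its boundary. Assume this, assume that $\Delta_i,t_i\le R$, and assume that none of the three exceptional events above occurs for $J=J_i$. By \eqref{eq:typical}, we have excluded a set of $\bar\P$-measure at most $C\eta$.

Now $\B$ is the only block of slab $i$ whose resampling can increase $T_Y$. Take net points $x,x'$ of $\B$ with $x-u_i,\,x'-v_i\in\Cyl_\delta$. In both $\Pi$ and $\Pi^{\B,2}$ the pair $(x,x')$ is $t$-regular, so its geodesic stays in $\B$ and $X(x,x')=X_\B(x,x')$. The two lists of $\B$ agree. By \eqref{eq:oneblock}, $T_Y^{\B,2}-T_Y\le3\eta\sigma$.

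On the excluded set we use \eqref{eq:V}, \eqref{eq:moments} and H\"older's inequality. The blocks are independent given the labels, so the Efron--Stein and Jensen inequalities yield
\begin{equation}\label{eq:fine}
\E\Var(F\mid\zeta)\le\sum_\B\E(T_Y^{\B,2}-T_Y)_+^2\le C\eta^{1/3}M\sigma^2 .
\end{equation}

\emph{Step 4: averaging.} Let $G=\E[F\mid\zeta]$. Since $\partial_\B G=\E[F-F^{\B,1}\mid\zeta]$, we have
\[
\|\partial_\B G\|_m^m\le2\E(T_Y^{\B,1}-T_Y)_+^m,\qquad m=1,2.
\]
Put $I_\B=\E(T_Y^{\B,1}-T_Y)_+$. The point $Y$ is uniform over $N^{d-1}$ cross-sections, and translating $Y$ has the same effect as translating $\B$ the opposite way. Thus $I_\B\le N^{-1}\sum_{\B'}I_{\B'}$, the sum being over the slab of $\B$. With $a_i=1+\E[V_i\mathbf 1_\Omega]$, \eqref{eq:V} gives
\[
\sum_{\B\subset\text{slab }i}\|\partial_\B G\|_2^2\le2a_i\sigma^2,\qquad
\sum_{\B\subset\text{slab }i}\|\partial_\B G\|_1^2\le\frac{4a_i^2\sigma^2}N .
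\]
By \eqref{eq:moments}, $\sum_ia_i^{3/2}\le CM$. Hence \eqref{eq:talagrand} with $\Theta=N^{1/4}$ and the Cauchy--Schwarz inequality give $\Var G\le C(p_*)M\sigma^2/\log N$. For $N=N(\eta)$ large, this and \eqref{eq:fine} show that $\Var F\le C\eta^{1/3}\sigma_{\ell^*}^2$.

Finally, $Y^1\le\ell^*/M$ and $|Y^\perp|\le CNKM^{-1/2}w_{\ell^*}$. If $M=M(\eta)$ is large, Lemma \ref{lem:regular} at scale $\ell^*$ gives $\|F-T(0,\ell^*e_1)\|_2\le\eta\sigma_{\ell^*}$. As $\eta$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chi}]
By Lemma \ref{lem:regular} we may pass to a subsequence along which
\[
b(\lambda)=\lim\E X_{\lambda L}/\sigma_L,\qquad \nu(\lambda)=\lim\Var X_{\lambda L}/\sigma_L^2
\]
exist and are continuous for $\lambda\ge0$. Moreover,
\begin{equation}\label{eq:growth}
0\le b(\lambda)\le\limsup\E|X_{\lambda L}|/\sigma_L\le C\lambda^{\chi^*}.
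\end{equation}

Suppose that $\nu\equiv0$. By isotropy and Lemma \ref{lem:regular}(c), $X(u,v)/\sigma_L-b(|u^1-v^1|/L)$ tends to zero in probability, uniformly on each cylinder $\Cyl_a$ of scale $L$. If $a$ is large, then with probability at least $1/2$ the path $r(0,2\lambda Le_1)$ has a vertex $z\in\Cyl_a$ with $z^1=\lambda L+o(L)$. By \eqref{eq:defect}, $b(2\lambda)\ge2b(\lambda)$ for all $\lambda$. Since $\chi^*<1$, \eqref{eq:growth} forces $b\equiv0$, and this contradicts Lemma \ref{lem:nondegenerate}. Thus $\nu(\lambda)>0$ for some $\lambda$, and Proposition \ref{prop:variance} shows that $\chi^*<1/2$.

We claim that $b(\lambda)>0$ for this $\lambda$; the argument is in the spirit of \cite{ADH}. Let $\ell=\lambda L$ and $\xi_i=X((i-1)\ell e_1,i\ell e_1)/\sigma_L$. By Lemma \ref{lem:regular}(c), shortening the segments by $\delta\ell$ at both ends has a small effect, and afterwards the variables are w.o.p.\ determined by disjoint slabs. So, along a subsequence, the $\xi_i$ converge jointly to i.i.d.\ variables with mean $b(\lambda)$ and variance $\nu(\lambda)$. We have $X_{M\ell}/\sigma_L\le\xi_1+\dots+\xi_M$. If $b(\lambda)=0$, the central limit theorem shows that $\limsup\E|X_{M\ell}|/\sigma_L$ grows at least like $\sqrt M$. This contradicts \eqref{eq:growth}. Hence there is a scale $\ell$ with
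\begin{equation}\label{eq:bias}
\liminf\E X_\ell/\sigma_\ell>0,\qquad\sigma_\ell=\ell^{\chi^*+o(1)}.
\end{equation}
In particular $\chi=\chi^*$, and the theorem is proved.
\end{proof}

\section{Nonhomogeneous PPP}\label{nonhomogeneous}

In this section the typical distance between particles is of order one, and the medium varies on a large scale $R$. Let $g$ be a smooth Riemannian metric and $f$ a smooth function on $B(0,R)\subset\R^d$, with
\begin{equation}\label{eq:slow}
K^{-1}\le f\le K,\quad K^{-1}I\le g\le KI,\quad|\nabla^jf|+|\nabla^jg|\le KR^{-j}\quad(j=1,2).
\end{equation}
Let $Q$ be a PPP with intensity $f\sqrt{\det g}$. The $g$-cost of a path is $\cost_g(\pi)=\sum_i|z_{i+1}-z_i|_{g(z_i)}^\alpha$, and $\D$ denotes the distance of the metric $f^{-2\beta}g$. Fix $0<\eps<1/100$ and put
\[
\Lambda=R^{\chi+\eps},\qquad\ell_0=R^{1-4\eps},\qquad W=\sqrt{R\Lambda},\qquad\rho=R^{\eps/(2\alpha)} .
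\]
Note that $\rho^\alpha\ll\Lambda\ll W\ll\ell_0$. Constants depend only on $d,\alpha,K,\eps$.

We will show that, up to distance $\ell_0$, passage times equal $\mu\D+O(\Lambda)$. After straightening a geodesic, the cost of a path differs from its homogeneous cost by a first-order term. The obvious bound for this term is $\ell_0W/R$, which is much larger than $\Lambda$. It cancels because all nearly optimal paths have almost the same second-moment matrix of steps. This rigidity comes from the behavior of a PPP under linear maps.

\begin{lem}\label{lem:linear}
W.o.p., for every symmetric matrix $A$ with $|A|\le1/2$ and every $\Pi$-path $\pi\subset B(0,R)$ with displacement $\Delta$,
\begin{equation}\label{eq:linear}
\cost((I+A)\pi)\ge\mu\det(I+A)^\beta\,|(I+A)\Delta|-\Lambda .
\end{equation}
\end{lem}

\begin{proof}
For fixed $A$, the set $\det(I+A)^{-1/d}(I+A)\Pi$ is a unit PPP. So Theorem \ref{thm:chi} and Lemma \ref{lem:spacing} give \eqref{eq:linear} with $\Lambda/2$. Take a union bound over a net of matrices of mesh $R^{-2}$. Passing to the net changes the two main terms by factors $1+O(R^{-2})$.
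\end{proof}

For a path with steps $e$ and displacement $\Delta$, define
\[
U(\pi)=\cost(\pi)-\mu\Delta^1,\qquad
\Theta(\pi)=\alpha\sum_e|e|^{\alpha-2}ee^{\mathsf T}-\mu\Delta^1\Sigma,\qquad\Sigma=\beta I+e_1e_1^{\mathsf T}.
\]
Both are additive under concatenation. We write $\langle A,A'\rangle=\tr(AA')$ for symmetric matrices.

\begin{lem}\label{lem:stress}
If $\pi$ satisfies \eqref{eq:linear} for all $A$, and $\lambda\ge\max\{\cost(\pi),\Lambda\}$, then $U(\pi)\ge-\Lambda$, $|\Delta|\le C\lambda$ and
\[
|\Delta^\perp|^2+|\Theta(\pi)|^2\le C\lambda\,(U(\pi)+\Lambda).
\]
\end{lem}

\begin{proof}
Taking $A=0$ gives $\mu|\Delta|\le2\lambda$ and $0\le\mu(|\Delta|-\Delta^1)\le U+\Lambda$. This bounds $|\Delta^\perp|^2=(|\Delta|-\Delta^1)(|\Delta|+\Delta^1)$. For general $A$, replace $|(I+A)\Delta|$ in \eqref{eq:linear} by the first coordinate of that vector, and expand both sides in $A$. We get
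\[
-\langle A,\Theta\rangle\le U+\Lambda+C|A||\Delta^\perp|+C|A|^2\lambda\le C(U+\Lambda)+C|A|^2\lambda .
\]
Since $|\Theta|\le C\lambda$, we may take $A=-c\Theta/\lambda$ with $c$ small.
\end{proof}

Fix distinct $u,v\in B(0,R/2)$ with $|u-v|\le2\ell_0$, and let $\gamma$ be the minimizing $\D$-geodesic between them. By \eqref{eq:slow}, the metric $f^{-2\beta}g$ has curvature $O(R^{-2})$ and injectivity radius at least $cR$ on $B(0,R/2)$. Comparison with spherical triangles \cite[Chapter II.1]{BH} therefore gives
\begin{equation}\label{eq:thin}
\D(u,z)+\D(z,v)-\D(u,v)\ge c\dist(z,\gamma)^2/\ell_0\qquad\text{if }|z-u|\le2\ell_0 .
\end{equation}
Parametrize $\gamma\colon[0,\ell]\to\R^d$ by arc length for the metric $f^{2/d}g$, and extend it as a geodesic to $[-W,\ell+W]$. Put
\[
a(t)=f(\gamma(t))^{-\alpha/d},\qquad\T=\{(t,y)\colon-W\le t\le\ell+W,\ |y|\le W\}\subset\R\times\R^{d-1}.
\]
Then $\D(u,v)=\int_0^\ell a(t)\,dt$ and $|a'|\le C/R$.

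\begin{lem}\label{lem:coordinates}
There are $C$-bi-Lipschitz maps $\Phi_\pm\colon\T\to B(0,R)$ with $\Phi_\pm(t,0)=\gamma(t)$, and symmetric matrices $H(t,y)$, linear in $y$, with the following properties.
\begin{enumerate}
\item[(a)] The intensity of $\Phi_+^{-1}(Q)$ is at most $1$, and that of $\Phi_-^{-1}(Q)$ is at least $1$.
\item[(b)] $|H|\le C|y|/R$, $|\partial_tH|\le C|y|/R^2$ and $\langle H,\Sigma\rangle=0$.
\item[(c)] The image under $\Phi_\pm$ of a step $e$ in $\T$ that starts at $(t,y)$ and has length $O(\rho)$ has $g$-cost
\[
a(t)\big(|e|^\alpha+\alpha|e|^{\alpha-2}e^{\mathsf T}H(t,y)e\big)+O(\Lambda/R)|e|^\alpha .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The geodesic equation gives $|\gamma''|\le C/R$ and $|\gamma'''|\le C/R^2$. By the Gram--Schmidt process we find a $d\times(d-1)$ matrix $F(t)$ such that $(\gamma',F)$ is orthonormal for $f^{2/d}g$, with $|F'|\le C/R$ and $|F''|\le C/R^2$. Under $(t,y)\mapsto\gamma(t)+F(t)y$, the intensity of $Q$ pulls back to $1+b(t)\cdot y+O(|y|^2/R^2)$, where $|b|\le C/R$ and $|b'|\le C/R^2$. Set
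\[
\Phi_\tau(t,y)=\gamma(t)+\Big(1+\tau-\frac{b(t)\cdot y}d\Big)F(t)y .
\]
The divergence of $(b\cdot y)y$ in $\R^{d-1}$ is $d\,(b\cdot y)$, and $W^2/R^2=\Lambda/R$. So the intensity pulled back by $\Phi_\tau$ is $1+(d-1+o(1))\tau+O(|y|^2/R^2)$. We obtain (a) by taking $\Phi_\pm=\Phi_\tau$ with $\tau=\mp C_1\Lambda/R$ and $C_1$ large. These maps are bi-Lipschitz because their differentials are within $o(1)$ of a constant matrix.

By Taylor's formula in $y$,
\[
\Phi_\tau^*g=f(\gamma(t))^{-2/d}\big(I+2H(t,y)\big)+O(|\tau|+|y|^2/R^2),
\]
where $H$ is linear in $y$ and each of its terms contains one factor $\nabla g(\gamma)$, $F'$ or $b$. This gives the two bounds in (b). It also gives (c), since the differential of $\Phi_\pm$ varies by $O(\Lambda/R)$ along a step.

Finally take $\tau=0$. From $f(\Phi_0)\sqrt{\det\Phi_0^*g}=1+O(|y|^2/R^2)$ we get, to first order in $y$, that $f(\Phi_0)^{-\beta}=f(\gamma)^{-\beta}(1+\beta\tr H)$. Hence the first variation of the $\D$-length of $\gamma$ in the direction $y(t)$ is
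\[
\int a(t)\,(\beta\tr H+H_{11})(t,y(t))\,dt .
\]
It vanishes for all compactly supported $y(\cdot)$, which means that $\langle H,\Sigma\rangle=0$.
\end{proof}

The next proposition is the core of the section. Its proof estimates a discrete Young integral \cite{Young}.

\begin{ppn}\label{prop:tube}
On the event of Lemma \ref{lem:linear}, and for large $R$, every $\Pi$-path $\pi\subset\T$ from $0$ to $\ell e_1$ with steps $O(\rho)$ and cost $O(\ell_0)$ satisfies
\[
\big|\cost_g(\Phi_\pm\pi)-\mu\D(u,v)-a(0)U(\pi)\big|\le R^{-3\eps}\big(U(\pi)+2\Lambda\big).
\]
\end{ppn}

\begin{proof}
Write $U=U(\pi)$. Cut $\pi$ into consecutive pieces $\pi_k$, $0\le k<2^J$, of cost at most $2\Lambda$, where $2^J\Lambda\le C\ell_0$. Some pieces may be trivial. By Lemma \ref{lem:stress} each has diameter $O(\Lambda)$. Let $(t_k,y_k)$ be the starting point of $\pi_k$, and let $\xi_k=a(t_k)H(t_k,y_k)$.

Sum Lemma \ref{lem:coordinates}(c) over the steps, replacing $a$ and $aH$ on each piece by their initial values. Since $\langle\xi_k,\Sigma\rangle=0$, we get
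\begin{equation}\label{eq:three}
\begin{split}
\cost_g(\Phi_\pm\pi)={}&\mu\sum_ka(t_k)(t_{k+1}-t_k)+\sum_ka(t_k)U(\pi_k)\\
&+\sum_k\langle\xi_k,\Theta(\pi_k)\rangle+O(\Lambda\ell_0/R).
\end{split}
\end{equation}
The first sum equals $\D(u,v)+O(\Lambda\ell_0/R)$. For the second, note that the partial sums of $U(\pi_k)$ lie in $[-\Lambda,U+\Lambda]$ and that $\sum_k|a(t_{k+1})-a(t_k)|\le C\ell_0/R$. Summation by parts shows that it equals $a(0)U+O(\ell_0/R)(U+2\Lambda)$.

For the third sum, let $I$ range over the dyadic intervals of indices with at least two elements, and let $I^-,I^+$ be its left and right halves. We identify these intervals with the corresponding subpaths. Let $\delta\xi(I^-)$ be the increment of $\xi$ across $I^-$. Since $\xi_0=0$, we have $\xi_k=\sum_{I\colon k\in I^+}\delta\xi(I^-)$, and so
\[
\sum_k\langle\xi_k,\Theta(\pi_k)\rangle=\sum_I\langle\delta\xi(I^-),\Theta(I^+)\rangle .
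\]
Both halves of $I$ have cost at most $\lambda=\Lambda\,\#I\le C\ell_0$. By Lemmas \ref{lem:stress} and \ref{lem:coordinates}(b),
\[
|\delta\xi(I^-)|\le\frac CR\sqrt{\lambda(U(I^-)+\Lambda)}+\frac{CW\lambda}{R^2}\le\frac CR\sqrt{\lambda(U(I^-)+2\Lambda)},
\]
where we used $W^2\lambda\le R^2\Lambda$. Also $|\Theta(I^+)|\le C\sqrt{\lambda(U(I^+)+2\Lambda)}$. So the term of $I$ is at most $C(\lambda/R)(U(I)+4\Lambda)$ in absolute value.

The intervals of a given size partition $\pi$, and there are $O(\ell_0/\lambda)$ of them. By additivity of $U$, they contribute $O(\ell_0/R)(U+2\Lambda)$ together. There are $O(\log R)$ sizes and $\ell_0/R=R^{-4\eps}$, so the result follows from \eqref{eq:three}.
\end{proof}

By Lemma \ref{lem:coordinates}(a) we can construct unit PPP $\Pi_\pm$ on $\R^d$ such that $\Pi_-\cap\T\subset\Phi_-^{-1}(Q)$ and $\Phi_+^{-1}(Q)\subset\Pi_+$. Observe also that $W^2/\ell_0=R^{4\eps}\Lambda$.

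\begin{lem}[Upper bound]\label{lem:upper}
W.o.p.\ there is a $Q$-path $\pi\subset B(\gamma,CW)$ from $u$ to $v$, with steps at most $\rho$, such that $\cost_g(\pi)\le\mu\D(u,v)+C\Lambda$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:chi} and Lemma \ref{lem:spacing}, w.o.p.\ the minimizing $\Pi_-$-path from $0$ to $\ell e_1$ has $U\le\Lambda$ and steps at most $c\rho$. It stays in $\T$, since a first vertex at distance $W/2$ or more from $[0,\ell]e_1$ would give $U\ge cW^2/\ell_0-2\Lambda$. Apply Proposition \ref{prop:tube}.
\end{proof}

Call a $Q$-path \emph{local} if it lies in $B(0,R/4)$, has diameter at most $\ell_0$ and has steps at most $\rho$.

\begin{lem}[Lower bound]\label{lem:lower}
\begin{enumerate}
\item[(i)] W.o.p., every local path $\pi$, with any endpoints $x,y$, satisfies $\cost_g(\pi)\ge\mu\D(x,y)-C\Lambda$.
\item[(ii)] For fixed $u,v$ there is a variable $X^+$ with the law of $X_\ell$ such that, w.o.p., every local path $\pi$ from $u$ to $v$ satisfies
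\begin{equation}\label{eq:precise}
\cost_g(\pi)\ge\mu\D(u,v)+a(0)X^+-C\rho^\alpha-3R^{-3\eps}\Lambda .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $X^+$ be $X_\ell$ computed in $\Pi_+$. We first prove \eqref{eq:precise} for $Q$-paths from $u$ to $v$ that have steps at most $2\rho$ and lie in $B(\gamma,cW)\subset\Phi_+(\T)$. The preimage of such a path is a $\Pi_+$-path. W.o.p.\ $|X^+|\le\Lambda$, and all these preimages have $U\ge X^+-\rho^\alpha$. If the cost exceeds $C\ell_0$ there is nothing to prove. Otherwise \eqref{eq:precise} follows from Proposition \ref{prop:tube}.

In particular, w.o.p.\ the following holds for all pairs $u,v$ of integer points as above: such paths have $g$-cost at least $\mu\D(u,v)-C_2\Lambda$.

Suppose that (i) fails with $C=C_2+1$, and take a counterexample $\pi$ with the fewest steps. At each interior vertex $z$ it splits into two paths that satisfy (i). Therefore
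\[
\mu\big(\D(x,z)+\D(z,y)-\D(x,y)\big)<(C_2+1)\Lambda .
\]
Move $x,y$ to the nearest integer points $u,v$. This changes the cost by $O(\rho^\alpha)$ and the distances by $O(1)$. By \eqref{eq:thin} the new path lies in $B(\gamma,cW)$, which contradicts the previous paragraph. This proves (i).

If a local path from $u$ to $v$ has a vertex outside $B(\gamma,cW)$, we apply (i) to its two parts. By \eqref{eq:thin} its $g$-cost is at least $\mu\D(u,v)+cR^{4\eps}\Lambda$. This completes the proof of (ii).
\end{proof}

\section{Manifolds}\label{manifolds}

We now smooth the density at a scale $h$. The choice of $h$ balances the smoothing error against the error in Section \ref{nonhomogeneous}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N=n^{1/d}$. For a small $\eps$ and a small constant $c_1$, define $h$ and $R$ by
\[
R=c_1Nh^{1-s/2},\qquad h^s=\Lambda/\ell_0=R^{\chi-1+5\eps}.
\]
Then $R$ is of the order of a positive power of $N$, and $h^s$ is of order $N^{-\theta_\eps}$, where $\theta_\eps\to\theta(s)$ as $\eps\to0$. It suffices to prove that w.o.p.\ $\Err_n\le C\rho^\alpha h^s$. We note that $W\le Rh^{s/2}\le Nh$ and $h^s\ge N^{-1+5\eps}$.

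If there is a boundary, extend $\M$ to a slightly larger manifold $\M'$, and extend $f$ to a positive $s$-H\"older function on it. Otherwise let $\M'=\M$. Convolution in charts with an even kernel of width $h$ gives a smooth $f_h$ with
\[
|f-f_h|\le Ch^s,\qquad|\nabla f_h|\le C\max\{1,h^{s-1}\},\qquad|\nabla^2f_h|\le Ch^{s-2}.
\]
Let $\D_h$ be the Fermat distance of $f_h$ on $\M'$. We can couple $Q_n$ with PPP $Q^\pm$ on $\M'$ of intensities $n(1\pm Ch^s)f_h$ so that w.o.p.
\[
Q^-\cap\M\subset Q_n\subset Q^+.
\]
For an i.i.d.\ sample this uses the Poisson tail bound and $h^s\ge n^{-1/2+5\eps/d}$.

Dilate $\M'$ by $N$. Every point of $N\M$ is then the center of a chart $B(0,R)$ in which the induced metric and the intensities of $NQ^\pm$ satisfy \eqref{eq:slow}. Under the dilation, the cost of a path becomes $Nn^\beta$ times the original one, and Fermat distances are multiplied by $N$. For steps at most $\rho$, the $g$-cost and the cost in $\R^D$ agree up to a factor $1+O(\rho/N)$. W.o.p.\ every point of $\M$ is within $c\rho/N$ of $Q_n$, so Lemma \ref{lem:spacing} applies. We return to the original units and put $r=\ell_0/N\le h^{1-s/2}$.

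If there is no boundary, let $\Psi$ be the identity. Otherwise $s\le1$, and we write $\M=\{\phi\ge0\}$ for a smooth $\phi$ with $\nabla\phi\ne0$ on $\partial\M$. Along a unit speed $\D_h$-geodesic, the second derivative of $\phi$ is $O(h^{s-1})$. Consider such a geodesic of length $O(r)$, together with its $CW/N$-neighborhood. On this set $\phi$ is at least the smaller of its values at the two endpoints, minus $Ch$. Let $\Psi$ be the flow of $\nabla\phi$ for time $C_3h$, with $C_3$ large. It moves points by $O(h)$ and changes $\D_h$-lengths by a factor $1+O(h^s)$.

\smallskip
\emph{Upper bound.} Fix $x,y\in\M$ and a minimizing curve for $\D_f(x,y)$. Cut its image under $\Psi$, at points $x_i$, into $O(1/r)$ arcs of length at most $cr$. Apply Lemma \ref{lem:upper} to $Q^-$ and each pair $x_i,x_{i+1}$. By the choice of $\Psi$ the resulting paths lie in $\M$, so they are $Q_n$-paths. Hence w.o.p.
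\[
n^\beta D_{Q_n}(x_i,x_{i+1})\le\mu(1+Ch^s)\D_h(x_i,x_{i+1})+C\Lambda/N .
\]
The last terms add up to $O(\Lambda/\ell_0)=O(h^s)$. By Lemma \ref{lem:spacing}, $n^\beta D_{Q_n}(x,\Psi x)\le C\rho^\alpha h^s$, and the same holds for $y$. Thus
\[
n^\beta D_{Q_n}(x,y)\le\mu\D_f(x,y)+C\rho^\alpha h^s.
\]
A union bound over a net of mesh $1/N$, and Lemma \ref{lem:spacing}, extend this to all $x,y$.

\smallskip
\emph{Lower bound.} Let $x,y\in\M$ be arbitrary. Cut a minimizing $Q_n$-path from $x$ to $y$ at the points $x_i$, where $x_0=x$ and $x_{i+1}$ is the first vertex after $x_i$ outside $B(x_i,cr)$, or $y$ if there is none. The pieces are local $Q^+$-paths in one of polynomially many fixed charts, so Lemma \ref{lem:lower}(i) applies to all of them. For each piece but the last, the error $C\Lambda/N$ is at most $Ch^s\D_h(x_i,x_{i+1})$. Therefore
\[
n^\beta D_{Q_n}(x,y)\ge\mu(1-Ch^s)\sum_i\D_h(x_i,x_{i+1})-Ch^s .
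\]
Concatenate the $\D_h$-geodesics between the $x_i$, apply $\Psi$, and join the ends to $x$ and $y$ by flow lines. The resulting curve lies in $\M$, so
\[
\D_f(x,y)\le(1+Ch^s)\sum_i\D_h(x_i,x_{i+1})+Ch^s .
\]
The last two inequalities complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
Only the lower bound is needed. Suppose first that $\chi=0$. Take $2n+1$ points of $\M$ at mutual distances at least $c/N$. If $\#Q_n\le2n$, two of them have the same closest particle, and so $\Err_n\ge c/N$.

Let now $\chi>0$. By \eqref{eq:bias} and the moment bounds from Lemma \ref{lem:regular}(a), there is a sequence $\ell\to\infty$ along which $\P(X_\ell\ge\ell^{\chi-o(1)})\ge c$. Put $R=c_1N$ and choose $n$ such that $\ell/\ell_0$ tends to a small positive constant.

Smoothing $f\in\mathcal H^2$ at scale $1/N$ keeps its first two derivatives bounded. So w.o.p.\ $Q_n$ is contained in a PPP of intensity $nf(1+O(N^{-1+\eps}))$ that satisfies \eqref{eq:slow} after dilation. Near the center of a chart, take $u,v$ whose geodesic has length $\ell$ in the sense of Section \ref{nonhomogeneous}. Over this length, the relative errors $N^{-1+\eps}$ and $\rho/N$ contribute $O(1)$.

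If the minimizing $Q_n$-path from $u$ to $v$ is local, we use \eqref{eq:precise}. If it is not, Lemma \ref{lem:lower}(i), applied to an initial piece, gives a larger lower bound. Since $0<\chi<1/2$, for small $\eps$ the quantity $\ell^{\chi-o(1)}=R^{\chi-4\eps\chi-o(1)}$ is much larger than both $\rho^\alpha$ and $R^{-3\eps}\Lambda=R^{\chi-2\eps}$. Thus $\Err_n\ge N^{\chi-1-2\eps}$ with probability at least $c$, for infinitely many $n$. Let $\eps\to0$.
\end{proof}

\section{The cost of confinement}\label{confinement}

For $s<2$ we use a density with a sharp ridge, which forces geodesics to wander less than they would like to. Let $U_{\ell,w}$ be the infimum of $U(\pi)=\cost(\pi)-\mu\ell$ over the $\Pi$-paths in the cylinder $\{0\le z^1\le\ell,\ |z^\perp|\le w\}$ that go from the left face to the right one.

\begin{lem}\label{lem:confinement}
For every small $\eta>0$ there are arbitrarily large $\ell$ such that, with $w=\ell^{(1+\chi)/2-\eta}$,
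\[
\E\min\{U_{\ell,w},\ell^{\chi+\eta}\}\ge\ell^{\chi-\eta}.
\]
\end{lem}

\begin{proof}
Let $\chi>0$ and take $\ell$ as in \eqref{eq:bias}. Then $w=o(w_\ell)$. By Lemma \ref{lem:regular}, the infimum of $X(u,v)$ over $u,v$ in the two faces differs from $X_\ell$ by $o(\sigma_\ell)$ in $L^1$. W.o.p.\ this infimum is at most $\ell^{\chi+\eta}$, and by Lemma \ref{lem:spacing} it is at most $U_{\ell,w}+\ell^{\chi/2}$. The claim follows from \eqref{eq:bias}.

The case $\chi=0$, which we cannot exclude, needs a different argument. Let $M=\lfloor\ell^{\eta/7}\rfloor$ and $K=M^5$. By Theorem \ref{thm:chi}, w.o.p.
\begin{equation}\label{eq:floor}
U(\pi)\ge-M^{1/4}\quad\text{for all $\Pi$-paths }\pi\subset B(0,2\ell).
\end{equation}
So it suffices to show that $\P(U_{\ell,w}<M^{1/2})<1/2$ for large $\ell$. Assume the opposite. We will find many nearly optimal routes, and then improve one of them too much by adding very few particles.

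Cut $[0,\ell]$ into $M$ equal intervals. For $j\in\{1,\dots,K\}^M$, let $\phi_j$ be a function equal to $10j_iw$ on the middle third of the $i$-th interval, with $|\phi_j'|\le CKMw/\ell$. The two shears $z\mapsto z\pm\phi_j(z^1)e_2$ preserve the law of $\Pi$. As in arguments of Mermin--Wagner type (see \cite{DEHP}), their first-order effects cancel: the images $\pi^\pm$ of a path satisfy
\[
\cost(\pi^+)+\cost(\pi^-)\le2\cost(\pi)\big(1+C\|\phi_j'\|_\infty^2\big),\qquad\ell\,\|\phi_j'\|_\infty^2\le CM^{-2}.
\]
Apply \eqref{eq:floor} to $\pi^-$ in the corresponding sheared process. We find that, with probability at least $1/3$, there is a self-avoiding $\Pi$-path $\pi_j$ crossing the cylinder sheared by $+\phi_j$ with $U(\pi_j)\le4M^{1/2}$. Call $j$ \emph{good} in this case. With probability at least $1/6$ there are at least $K^M/6$ good $j$.

Fix such a configuration. We may assume that \eqref{eq:floor} holds and that no unit ball in $B(0,2\ell)$ contains more than $1/\tau$ particles, where $\tau=M^{-1/(4\alpha+4d)}$. By \eqref{eq:floor}, a step of $\pi_j$ of length $\lambda$ has $\lambda^\alpha-\mu\lambda\le6M^{1/2}$, so $\lambda\le M$. To leave the unit ball around one of its vertices, $\pi_j$ must take a step of length at least $\tau$. Hence over each middle third it has $c\ell/M^2$ steps of length at least $\tau$, separated from each other and from the ends of the third by at least $1$.

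Inserting a particle within $c\tau$ of the midpoint of such a step saves at least $c\tau^\alpha\ge M^{-1/4}$. So for each good $j$ and each $i$ there is a set $S_{i,j}$ of volume $\ell/M^3$ consisting of such positions over the $i$-th interval. The sets $S_{i,j}$ and $S_{i',j'}$ are disjoint unless $i=i'$ and $j_i=j_i'$.

Add an independent PPP of intensity $1/\ell$. It hits each $S_{i,j}$ with probability $p=1-e^{-M^{-3}}$. Let $\mathsf N$ be the number of good $j$ for which all of $S_{1,j},\dots,S_{M,j}$ are hit. Then
\[
\E\mathsf N\ge\tfrac16(Kp)^M,\qquad\E\mathsf N^2\le K^M(p+Kp^2)^M\le2(Kp)^{2M},
\]
so $\P(\mathsf N>0)\ge1/72$. Thus, with probability bounded away from zero, a PPP of intensity $1+1/\ell$ has a path in $B(0,2\ell)$ with $U\le4M^{1/2}-M^{3/4}$. By scaling, this process w.o.p.\ satisfies \eqref{eq:floor} up to an additive constant. This is a contradiction.
\end{proof}

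\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
Identify the flat ball with $B(0,4r_0)\subset\R^d$. Let
\[
f(z)=f_0\big(1-\phi(z)|z^\perp|^s\big),
\]
where $\phi\ge0$ is small, smooth, supported in this ball and equal to a positive constant on $B(0,3r_0)$. Outside the ball $f=f_0$, and $f_0$ is chosen so that $\int f=1$. Then $f\in\mathcal H^s$.

Consider first the Poisson case, and dilate by $N=(nf_0)^{1/d}$. In $B(0,3r_0N)$ the intensity becomes $1-c(|z^\perp|/N)^s$, so there we may regard the sample as a subset of $\Pi$. Take $\ell,w$ from Lemma \ref{lem:confinement}, and choose $n$ so that $N$ is of order $w\ell^{(1-\chi-6\eta)/s}$. With $\ell'=\ell^{1-4\eta}$, both
\begin{equation}\label{eq:balance}
w^2/\ell'\quad\text{and}\quad\ell'(w/N)^s\qquad\text{are of order }\ell^{\chi+2\eta}.
\end{equation}
Put $m=\lfloor r_0N/\ell\rfloor$. Because $s<2$, we have $m\ge N^c$ for small $\eta$, with $c$ independent of $\eta$.

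By Theorem \ref{thm:chi} and scaling, w.o.p.\ the following holds for all sample paths in $B(0,3r_0N)$ with displacement $|\Delta|\le4\ell$. Their cost is at least $\mu|\Delta|-\ell^{\chi+\eta}$. If they lie in $\{|z^\perp|\ge w/2\}$, it is at least $\mu(1+c(w/N)^s)|\Delta|-\ell^{\chi+\eta}$.

Let $\pi$ be the minimizing sample path from $0$ to $m\ell e_1$. W.o.p.\ its steps are at most $\ell^\eta$. Let $U^{(i)}$ be the translate of $U_{\ell,w}$ by $i\ell e_1$. We claim that w.o.p.
\begin{equation}\label{eq:ridge}
\cost(\pi)\ge\mu m\ell+\sum_{i=0}^{m-1}\min\{U^{(i)},\ell^{\chi+\eta}\}.
\end{equation}
If $\pi$ leaves $B(0,2r_0N)$, this is clear from Theorem \ref{thm:chi}. Otherwise extract from the polygonal line of $\pi$ a crossing $\pi_i$ of each slab $\{i\ell\le z^1\le(i+1)\ell\}$, contained in that slab. Subdividing a step lowers its cost, so $\cost(\pi)\ge\sum_i\cost(\pi_i)$. If $\pi_i$ stays in $\{|z^\perp|\le w\}$, then $U(\pi_i)\ge U^{(i)}$. If it reaches distance $2\ell$ from its starting point, then $U(\pi_i)\ge c\ell$.

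In the remaining case, take a vertex $z$ of $\pi_i$ with $|z^\perp|>w$. Follow $\pi_i$ from $z$ towards the farther end, up to the first vertex $z'$ with $|z'^\perp|<w/2$ or $|z'-z|\ge\ell'$. If $|z'^\perp|<w/2$, this portion has moved sideways by $w/2$ within distance $2\ell'$. If not, it has travelled a distance $\ell'$ inside $\{|z^\perp|\ge w/2\}$. Either way, \eqref{eq:balance} shows that it has $U\ge c\ell^{\chi+2\eta}$. The two other portions of $\pi_i$ have $U\ge-\ell^{\chi+\eta}$. Hence $U(\pi_i)\ge\ell^{\chi+\eta}$, and \eqref{eq:ridge} is proved.

Take expectations in \eqref{eq:ridge} and use Lemmas \ref{lem:confinement} and \ref{lem:spacing}. The Fermat distance between the endpoints is $f_0^{-\beta}m\ell/N$, so for small $\eta$
\[
\E\Err_n\ge\frac{c}{N}\big(m\ell^{\chi-\eta}-CN^\eta\big)\ge c\,\ell^{\chi-1-\eta}.
\]
An i.i.d.\ sample is w.o.p.\ contained in a PPP of intensity $nf(1+N^{-1+\eta})$, and the resulting error is absorbed by the term $CN^\eta$. Finally, as $\eta\to0$,
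\[
\frac{(1-\chi+\eta)\log\ell}{\log N}\longrightarrow\frac{1-\chi}{(1+\chi)/2+(1-\chi)/s}=\theta(s).\qedhere
\]
\end{proof}

\begin{rem}\label{rem:boundary}
Let $d=2$ and suppose that $\M$ contains a flat half-disc $\{|z|<4r_0,\ z^\perp\ge0\}$ whose diameter lies in $\partial\M$. The density above with $s=1$ is then smooth on $\M$. The proof applies without change, because it uses only an upper bound on the intensity. Hence, in the presence of a boundary, the exponent can be exactly $\theta(1)$ even for a smooth density.
\end{rem}

\end{document}
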